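\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\Fb}{\overline{\mathbf F}_2}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{On the equation $a^p+b^p+c^p=0$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the solutions of Fermat's equation in an arbitrary number field for which $abc$ is prime to~$2$. We prove that for each odd $d$, and all sufficiently large primes $p$, no field of degree $d$ contains such a solution. In even degree we obtain a strong restriction on the reduction of a solution modulo~$2$. The results are uniform in the field and make no assumption on its signature, units or class group. The proof uses no elliptic curves. Quadratic reciprocity forces a family of Dedekind sums with denominator $p$ to have constant parity, and a comparison of two exponents shows that this can happen only finitely often.
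\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, and consider, for a prime $p\ge5$, the equation
\[
a^p+b^p+c^p=0,\qquad a,b,c\in K^*. \tag{$\star$}
\]
Call a solution \emph{odd} if $a$, $b$ and $c$ have the same valuation at each prime dividing~$2$. Over $\Q$ there are no odd solutions, since a sum of three odd integers is odd. This remark is what gives the Frey curve its multiplicative reduction at~$2$. Ribet's article \cite{Ri} on $a^p+2^\alpha b^p+c^p=0$ shows how much may depend on parity. There the solutions with $abc$ even fall to the argument that proves Fermat's Last Theorem. Those with $\alpha=1$ and $abc$ odd needed further work, which was completed by Darmon and Merel~\cite{DM}.

Over number fields, odd solutions are an issue for $(\star)$ itself. If $\omega$ is a primitive cube root of unity, then $(1,\omega,\omega^2)$ is one. The expected answer is formulated in~\cite{FKS}.

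\begin{conjecture}
If $\omega\notin K$, then $(\star)$ has no solution for sufficiently large~$p$.
\end{conjecture}

The basic result in this direction is due to Freitas and Siksek \cite[Theorem~3]{FS}. We quote it for fields of odd degree, writing $S$ for the set of primes of $K$ above~$2$. For recent progress on real quadratic fields, see~\cite{FK}.

\begin{theorem}\label{old}
Let $K$ be totally real of odd degree. Suppose that for each solution of $\lambda+\mu=1$ in $S$-units there is a $\mathfrak q\in S$ such that
\begin{enumerate}
\item[(i)] $\max(|\ord_{\mathfrak q}\lambda|,|\ord_{\mathfrak q}\mu|)\le4\ord_{\mathfrak q}2$;
\item[(ii)] either $\mathfrak q$ has norm $2$, or $\ord_{\mathfrak q}(\lambda\mu)\equiv\ord_{\mathfrak q}2\not\equiv0 \bmod 3$.
\end{enumerate}
Then Conjecture~1 is true for~$K$.
\end{theorem}

Condition (ii) is there to deal with odd solutions. It fails as soon as $K$ contains two units with sum~$1$. In that case $\lambda a^p+\mu b^p+c^p=0$ has the odd solution $(1,1,-1)$ for every $p$, and the conductor of a Frey curve does not distinguish this equation from~$(\star)$. For a general number field there is a more basic difficulty: the modularity and level lowering theorems are not available.

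Our two main results hold over fields of any signature.

\begin{theorem}\label{main}
Let $d$ be odd. There is a constant $P(d)$ such that, for every prime $p>P(d)$, equation $(\star)$ has no odd solution in any number field of degree~$d$.
\end{theorem}

\begin{theorem}\label{general}
Let $d\ge1$. There is a constant $P(d)$ with the following property. If $p>P(d)$ and $(a,b,c)$ is an odd solution of $(\star)$ in a field $K$ of degree $d$, then the characteristic polynomial of $-a^p/c^p$ for $K/\Q$ is congruent modulo $2$ to
\[
g(T)^2\quad\text{or}\quad (T^2+T+1)\,g(T)^2
\]
for some $g\in\F_2[T]$.
\end{theorem}

The factor $T^2+T+1$ is required by the solution $(1,\omega,\omega^2)$. As both polynomials have even degree, Theorem~\ref{main} follows from Theorem~\ref{general}. For certain twisted forms of Fermat's equation every solution is odd, and we get a complete answer.

\begin{corollary}
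There is an absolute constant $P$ such that $\Tr_{E/\Q}(\alpha^p)\ne0$ whenever $p>P$ is prime, $E$ is a cubic field in which $2$ is inert, and $\alpha\in E^*$.
\end{corollary}

The proof starts from the symbol $\{1-x,1-y\}$ on the curve $x^p+y^p=1$, which was studied by Ross~\cite{Ro}, and from its translates $\{1-\zeta^ux,1-\zeta^vy\}$ with $\zeta^p=1$. The corresponding Hilbert symbols are trivial away from~$2$, so reciprocity gives about $p$ conditions at~$2$ (\S2). These conditions prescribe the parity of generalized Dedekind sums with denominator $p$, that is, the signs of the square root of a modular unit at the cusps with that denominator (\S3). In \S5 we compare two exponents $p$ and $p'$ whose difference is highly divisible, and conclude that a related square root belongs to a congruence subgroup. Its Fourier expansion (\S4) then yields Theorem~\ref{general}.

Quadratic reciprocity was applied to Fermat's equation with even exponent by Terjanian~\cite{Te}. Closer to our setting, Chen, Efemwonkieke and Sun \cite{CES} combine Hilbert reciprocity with the modular method over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$, for $p$ in certain congruence classes. The use of bounded denominators to study roots of modular units is due to Kubert and Lang~\cite{KL}. The question of what the cusps with one denominator can detect was considered, for powers of a fixed prime, by Kim and Sun~\cite{KS}. Our use of the large sieve follows Linnik's work on the least non-residue.

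We do not prove Conjecture~1. The method says nothing about solutions which are $2$-adically close to a trivial one, and in even degree it does not eliminate all odd solutions. Because two exponents are compared, we obtain no value for $P(d)$. A proof of Vojta's conjecture, which would imply Conjecture~1, has recently been announced with the arguments omitted; see \cite[\S1.4]{Tu}. Nothing below depends on it.

\section{Hilbert symbols}

Given an odd solution in a field $K$ of degree $d$, put $x=-a/c$ and $y=-b/c$. Then $x^p+y^p=1$, and $x$ and $y$ are units in $\mathcal O=\mathcal O_K\otimes\Z_2$. We write $(\alpha,\beta)$ for the quadratic Hilbert symbol. The Steinberg relation gives
\begin{equation}\label{st}
(\alpha,\beta)=(-\alpha\beta,\alpha+\beta)\qquad\text{if }\alpha+\beta\ne0 .
\end{equation}
For a finite field $k$ of characteristic $2$, we write $\Tr_k$ for the trace to $\F_2$ and $[\zeta]\in W(k)$ for the Teichm\"uller lift of $\zeta\in k$. Note that $[\zeta]$ is a square.

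\begin{proposition}\label{rec}
Let $\zeta^p=1$ and $u,v\in\Z$. The product of the symbols $(1-\zeta^ux,1-\zeta^vy)$ over the primes of $K(\zeta)$ dividing $2$ is equal to~$1$.
\end{proposition}

\begin{proof}
By Hilbert reciprocity it suffices to show that the symbol is trivial at every other place. At a real place $\zeta=1$, and $x$ and $y$ cannot both exceed~$1$.

Consider a prime of odd residue characteristic. Suppose first that $x$ and $y$ are integral there. If both entries are units, the symbol is trivial. If $\zeta^ux\equiv1$, then $y\equiv0$, so the second entry is a square. The case $\zeta^vy\equiv1$ is symmetric.

Otherwise $x$ and $y$ both have poles and $(-y/x)^p\equiv1$, so that $-y/x$ is a square. Modulo squares the entries are then $-x$ and $x$, and $(-x,x)=1$.
\end{proof}

The symbols at $2$ depend algebraically on the roots of unity.

\begin{lemma}
Let $F/\Q_2$ be finite, with residue field $k_0$, and let $x,y\in\mathcal O_F^*$. There is a polynomial $P\in AB\,k_0[A,B]$ such that, in the unramified extension of $F$ with residue field $k$,
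\[
(1-[\zeta]x,\,1-[\xi]y)=(-1)^{\Tr_kP(A,B)},\qquad
A=\frac{\zeta\bar x}{1+\zeta\bar x},\quad B=\frac{\xi\bar y}{1+\xi\bar y}.
\]
Here $k/k_0$ is any finite extension, and $\zeta,\xi\in k$ satisfy $\zeta\bar x\ne1$ and $\xi\bar y\neq1$.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer of $F$ and $e$ its ramification index. Let $\mathcal A$ be the perfect closure of $k_0[A,B]$, and put
\[
\mathcal U^n=1+\pi^n\bigl(\mathcal O_F\otimes_{W(k_0)}W(\mathcal A)\bigr).
\]
Each $k_0$-homomorphism $s\colon\mathcal A\to k$ specializes these groups into the unramified extension with residue field~$k$. Call a function of $s$ \emph{regular} if it has the form $(-1)^{\Tr_ks(P)}$ with $P\in\mathcal A$. Elements of $\mathcal U^{2e+1}$ specialize to squares.

We first show that $(\pi,\alpha)$ is regular for $\alpha\in\mathcal U^n$, by descending induction on $n\geq1$. If $n=2e$, write $\alpha=1+4\alpha'$; the symbol is $(-1)^{\Tr_k s(\bar\alpha')}$. If $n<2e$, we may assume that $\alpha=1-[f]\pi^n$ with $f\in\mathcal A$. For odd $n$ the symbol is trivial by the Steinberg relation. For even $n$, the element $\alpha$ is the square of $1+[\sqrt f]\pi^{n/2}$ modulo $\mathcal U^{n+1}$.

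Next, $(\alpha,\beta)$ is regular for $\alpha\in\mathcal U^m$ and $\beta\in\mathcal U^n$, by descending induction on $m+n$. We may assume that $\alpha=1-[f]\pi^m$. Put $\gamma=\alpha+[f]\pi^m\beta\in\mathcal U^{m+n}$. By \eqref{st},
\begin{equation}\label{step}
(\alpha,\beta)=(-\alpha\beta,\gamma)\,(\pi,\gamma)^m,
\end{equation}
both sides being $1$ if $s(f)=0$. Since $-\alpha\beta\in\mathcal U^1$, the right side is regular.

Apply this to $\alpha=[1+A]-[A/\bar x]x$ and $\beta=[1+B]-[B/\bar y]y$. These specialize to $1-[\zeta]x$ and $1-[\xi]y$ up to squares. Squaring $P$ does not change its traces, so we may take $P$ to be a polynomial. The symbol is trivial when $A=0$ or $B=0$, so we may add $P(A,0)+P(0,B)+P(0,0)$ to~$P$. This makes $P$ divisible by~$AB$.
\end{proof}

Let $Z_0$ be a finite set of pairs $z=(x_z,y_z)\in(\Fb\smallsetminus\F_2)^2$. Assume that $Z_0$ is stable under squaring and that
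\begin{equation}\label{sep}
\text{each of $x_z$, $y_z$ and $x_z/y_z$ determines $z\in Z_0$.}
\end{equation}
We call $R\in\F_2(U,V)$ \emph{admissible} if it is given, for such a set, as $R=\sum_{z\in Z_0}R_z$, where
\[
R_z\in A_zB_z\,\Fb[A_z,B_z],\qquad A_z=\frac{x_zU}{1+x_zU},\quad B_z=\frac{y_zV}{1+y_zV}.
\]
For odd $c$ prime to the orders of the $x_z$ and $y_z$, put
\[
S_c(u,v)=\sum_{\zeta\in\mu_c(\Fb)}R(\zeta^u,\zeta^v)\in\F_2 .
\]

An odd solution with $p>2^d$ gives rise to an admissible function. Let $Z_0$ be the set of images of $(x,y)$ under the homomorphisms $\iota\colon\mathcal O\to\Fb$. The $x_z$ and $y_z$ have order prime to $p$ and satisfy $x_z^p+y_z^p=1$, so \eqref{sep} holds. Each $\iota$ factors through the residue field of a prime $\mathfrak q\mid2$. Let $P_\iota$ be the image under $\iota$ of the polynomial that the lemma attaches to $K_{\mathfrak q}$, and put
\[
R_z=\sum_{\iota(x,y)=z}P_\iota(A_z,B_z).
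\]
Now multiply the identities of Proposition~\ref{rec} over the factors of $K[T]/(T^p-1)$, and write each trace as a sum of conjugates. The result is
\begin{equation}\label{van}
S_p(u,v)=0\qquad\text{for all }u,v\in\Z .
\end{equation}

The symbols in the lemma depend only on $x$ and $y$ modulo~$8$. Moreover, there are only finitely many \'etale $\Q_2$-algebras of degree~$d$. Hence \emph{we may choose $R$ from a finite list which depends only on~$d$.}

\section{Dedekind sums}

In this section and the next two, $R$ is a fixed admissible function. Choose $N=2^\nu N_0$, with $\nu\ge1$ and $N_0$ odd, such that $Z_0\subset\mu_{N_0}^2$ and $2^\nu$ exceeds the degrees of the polynomials~$R_z$. The sums $S_c$ obey the following reciprocity law.

\begin{proposition}\label{three}
Let $c,c',u,v$ be positive integers with $c$ prime to $N$, and suppose that
\[
u\equiv0 \bmod N,\qquad v\equiv-c \bmod N,\qquad c'\equiv c \bmod Nu.
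\]
Then $S_c(u,v)+S_v(u,c)=S_{c'}(u,v)+S_v(u,c')$.
\end{proposition}

\begin{proof}
We sum the residues of
\[
\frac{R(w^u,w^v)\,dw}{w(w^c-1)}
\]
on the projective line over $\Fb$. There is no pole at $0$ or~$\infty$. The poles lie in three sets: $\mu_c$, the roots of the equations $w^u=1/x_z$, and the roots of the equations $w^v=1/y_z$. These sets are disjoint. Indeed, $x_z$ and $y_z$ are non-trivial $N$th roots of unity, whereas $w^v$ has order prime to $N$ on the first set, and $w^u$ has order prime to $N$ on the first and third.

The first set contributes $S_c(u,v)$. On the second set $(w^{Nu}-1)R(w^u,w^v)$ is regular, so its contribution is the same for $c$ and~$c'$.

For the third set, consider a single term $g_1(U)g_2(V)$ of $R_z$. Its poles in this set are the points $\eta s_0$, where $\eta\in\mu_v$ and $s_0\in\mu_{N_0}$ is the solution of $s_0^v=1/y_z$. Put $w=\eta s$. Since $(s^N-1)g_2(s^v)$ is regular at $s_0$, we may replace $s^u$ by $1$ and $s^c$ by $s^{-v}$ without changing the residue. In the local coordinate $V=s^v$, the residue becomes
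\[
g_1(\eta^u)\operatorname*{Res}_{V=1/y_z}\frac{g_2(V)\,dV}{\eta^c-V}
=g_1(\eta^u)\bigl(g_2(\eta^c)+g_2(\infty)\bigr).
\]
Thus the third set contributes $S_v(u,c)$ plus a quantity independent of~$c$.
\end{proof}

We need some notation for periodic functions. Let $M=2^\kappa M_0$ with $M_0$ odd. A function $E\colon\Z^2\to\Fb$ of period $M$ in each variable has a unique expression
\begin{equation}\label{spec}
E(i,j)=\sum_{z\in\mu_{M_0}^2}x_z^i\,y_z^j\,\varepsilon_z(i,j),
\end{equation}
where each $\varepsilon_z$ has period $2^\kappa$. We write $E_z$ for the term indexed by~$z$. The \emph{spectrum} of $E$ is the set of $z$ with $E_z\ne0$.

Expand $R=\sum_{i,j\ge1}r(i,j)U^iV^j$. Then $r$ extends to a function on $\Z^2$ with period $N$ and spectrum in $Z_0$, and $r_z$ gives the coefficients of~$R_z$.

Fix a class $c_0\in(\Z/N\Z)^*$, and let $T_1$ and $T_2$ be the shifts by $1$ in the two variables. As $x_z,y_z\ne1$, the operators $1+T_1^n$ and $1+T_2^n$, for $n$ prime to $N$, are invertible on functions with period $N$ and spectrum in~$Z_0$. Define $h\colon\Z^2\to\F_2$, with spectrum in $Z_0$, by
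\[
r=(1+T_1^{c_0})(1+T_2^{c_0})h.
\]
If $c>0$ and $c\equiv c_0 \bmod N$, the generating series telescopes. It shows that $R$ agrees on $\mu_c\times\mu_c$ with $\sum_{1\le k,l\le c}h(k,l)U^kV^l$. Therefore
\begin{equation}\label{count}
S_c(u,v)=\sum_{\substack{1\le k,l\le c\\ uk+vl\equiv0 \bmod c}}h(k,l).
\end{equation}

Write $h=(1+T_1)(1+T_2)h'$, lift $h'$ to an integer-valued function $H'$ of period $N$, and put $H=(1-T_1)(1-T_2)H'$. Then $H$ lifts $h$ and has mean zero in each variable separately. Put
\begin{gather*}
J(i,j)=H(i,c_0j)-H(i,c_0j+c_0),\qquad e(i,j)=J(i,j)-J(i+c_0,j),\\
e^+(i,j)=e(i,j)+e(-i,-j).
\end{gather*}
Note that $e(i,j)\equiv r(i,c_0j) \bmod 2$. With $\ee(\tau)=\exp(2\pi\sqrt{-1}\,\tau)$, define on the upper half-plane
\[
\Lambda(\tau)=\sum_{i\ge1}\ \sum_{j \bmod N}e^+(i,j)\log\bigl(1-\ee(i\tau+j/N)\bigr),
\]
using the principal branch of the logarithm.

\begin{lemma}
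Let $c>0$, $c\equiv c_0 \bmod N$, and let $b$ be prime to~$c$. Let $\tau$ tend to $b/c$ vertically. Then $\operatorname{Re}\Lambda(\tau)=O(|\log\operatorname{Im}\tau|)$, and $\operatorname{Im}\Lambda(\tau)$ tends to $\kappa_c+2\pi n$. Here $\kappa_c$ does not depend on $b$, and $n$ is an integer with
\[
n\equiv S_c(-Nb,1) \bmod 2 .
\]
\end{lemma}

\begin{proof}
Write $i=k+cm$ with $1\le k\le c$ and $m\geq0$. For fixed $k$ and $j$, the coefficients $e^+(k+cm,j)$ have bounded partial sums in~$m$. Summation by parts gives the estimate for the real part.

For the imaginary part, consider first the terms with coefficient $e(i,j)$. The function
\[
s\longmapsto\arg\bigl(1-\ee(bk/c+j/N)\exp(-s)\bigr)\qquad(s>0)
\]
has bounded derivative and integrable second derivative. Its limit at $0$ is $\pi((bk/c+j/N))$, where $((\ ))$ is the usual sawtooth function. The sequence $J(k+cm,j)$ also has bounded partial sums. Summing by parts twice, we find that these terms tend to
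\begin{equation}\label{saw}
\pi\sum_{k=1}^{c}\ \sum_{j \bmod N}J(k,j)\,((bk/c+j/N)).
\end{equation}
The terms with coefficient $e(-i,-j)$ are treated in the same way, with $-J(c-i,-j)$ in place of $J(i,j)$. After the substitution $(k,j)\mapsto(c-k,-j)$, they give \eqref{saw} with $k$ running from $0$ to $c-1$. The terms $k=0$ and $k=c$ do not depend on~$b$.

If $G$ is a function of mean zero on $\Z/N\Z$ and $N\theta\notin\Z$, then
\[
\sum_{j \bmod N}\bigl(G(-j)-G(-j-1)\bigr)((\theta+j/N))=-G(\lfloor N\theta\rfloor).
\]
Indeed, both sides are step functions of mean zero with the same jumps. For $0<k<c$, take $G(n)=H(k,-cn)$ and $\theta=bk/c$. The inner sum in \eqref{saw} is then $-H(k,l)$, where $0<l<c$ and $l\equiv Nbk \bmod c$. The assertion now follows from \eqref{count}, since the term $h(c,c)$ can be absorbed into~$\kappa_c$.
\end{proof}

\section{The square root of a modular unit}

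We recall some facts about Siegel functions \cite[Ch.~2]{KL}. For non-zero $w=(i,j)\in(\Z/N\Z)^2$, let $g_w$ be the Siegel function with index $w/N$, which is well defined up to a constant. Let $g_0$ be the square of Dedekind's eta function. Up to a constant and a power of $\ee(\tau)$,
\[
g_w(N\tau)=\prod_{\substack{n\ge1\\ n\equiv i\ (N)}}\bigl(1-\ee(n\tau+j/N)\bigr)
\prod_{\substack{n\ge1\\ n\equiv -i\ (N)}}\bigl(1-\ee(n\tau-j/N)\bigr).
\]
The $g_w$ have no zeros or poles in the upper half-plane. They are modular for $\Gamma(12N^2)$, of weight $0$ if $w\ne0$ and of weight $1$ if $w=0$. In these weights, $\gamma\in\SL_2(\Z)$ carries $g_w$ to a constant multiple of~$g_{w\gamma}$.

Let $q\nmid N$ be a prime, and let $a$ and $a'$ be integers with distinct non-zero residues modulo~$q$. Put $L=24N^3q^2$ and
\[
\varphi(\tau)=\exp\tfrac12\bigl(\Lambda(\tau+a/q)-\Lambda(\tau+a'/q)\bigr).
\]
Up to a constant,
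\begin{equation}\label{sq}
\varphi(\tau/N)^2=\prod_w\left(\frac{g_w(\tau+Na/q)}{g_w(\tau+Na'/q)}\right)^{e(w)} .
\end{equation}
The automorphy factors for $w=0$ cancel, so $\varphi^2$ is a modular unit for $\Gamma(L/2)$. Thus $\Gamma(L/2)$ acts on $\varphi$ through a character with values~$\pm1$.

\begin{proposition}\label{noncong}
Suppose that $\varphi$ is invariant under $\Gamma(L)$. If $z\in Z_0$ and $z^{-1}\notin Z_0$, then $R_z=Q^2+Q$ for some $Q\in\Fb(U,V)$.
\end{proposition}

\begin{proof}
Let $M$ divide $N$, and let $E\colon\Z^2\to\F_2$ have period~$M$. For $\theta,\theta'\in\mu_q(\mathbf C)$ put
\[
\Pi_M(E)=\prod_{i\ge1}\ \prod_{j \bmod M}
\left(\frac{1-\zeta_M^j(\theta X)^i}{1-\zeta_M^j(\theta'X)^i}\right)^{E(i,j)},
\qquad\zeta_M=\ee(1/M).
\]
This is well defined modulo squares in the group $1+X\overline\Z[[X]]$. For a matrix $\gamma$ write $E^\gamma(w)=E(w\gamma)$. Say that $E$ is \emph{null of level $M$} if, for some $\theta\ne\theta'$, the series $\Pi_M(E^\gamma)$ is a square in this group for all $\gamma\in\GL_2(\Z/M\Z)$.

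\smallskip
\emph{Step 1: the function $r^+(w)=r(w)+r(-w)$ is null of level $N$.}
Lift a given element of $\SL_2(\Z/N\Z)$ to $\gamma\in\Gamma(q^2)$. The conjugates of $\gamma$ by the translations through $Na/q$ and $Na'/q$ are integral and congruent to $\gamma$ modulo~$N$. By \eqref{sq}, the function $\varphi(\gamma\tau/N)^2$ is therefore a constant times a product of the above shape. The exponents are $e^+(w\gamma^{-1})$, and $X=\ee(\tau/N)$, $\theta=\ee(a/q)$, $\theta'=\ee(a'/q)$.

By hypothesis, the square root of this product is a modular function for a congruence subgroup. It is holomorphic on the upper half-plane and has coefficients in $\Q(\zeta_{Nq})$. Such a function has bounded denominators: multiply by a power of $\Delta$ and use the integral bases of \cite[Theorem~3.52]{Sh}. Since its square is integral, Gauss's lemma shows that it is integral.

The automorphism $\zeta_N\mapsto\zeta_N^\lambda$ which fixes $\mu_q$ rescales the variable~$j$. This extends the conclusion from $\SL_2$ to $\GL_2$. As $e^+(i,j)\equiv r^+(i,c_0j) \bmod 2$, the claim follows.

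\smallskip
Put $Z=Z_0\cup Z_0^{-1}$. In the next two steps, $E$ is null of level $M=2^\kappa M_0$ and has spectrum in~$Z$. We use the notation~\eqref{spec}.

\smallskip
\emph{Step 2: if $\kappa=0$ then $E=0$. If $\kappa\ge1$, and $w$ is one of $(0,1)$, $(1,0)$, $(1,-1)$, then}
\begin{equation}\label{half}
E\bigl(w'+\tfrac M2w\bigr)=E(w')\qquad\text{whenever }w'\not\equiv0,w \bmod 2 .
\end{equation}
Change basis so that $w=(0,1)$. By \eqref{sep}, at most two elements of $Z$ then have any given second coordinate~$y_z$.

The logarithmic derivative of a square is divisible by~$2$. Apply this to $\Pi_M(E^\gamma)$ with $\gamma=\operatorname{diag}(\lambda,1)$, and look at the coefficient of $X^n\,dX/X$ for $n\mid M_0$. As $\theta^n-\theta'^n$ is prime to $2$, we get
\begin{equation}\label{coef}
\sum_{il=n}\ \sum_{j \bmod M}E(\lambda i,j)\,\zeta_M^{jl}\equiv0 \bmod 2\Z[\zeta_M].
\end{equation}
Let $\mathcal R=\Fb[T]/(T^{2^{\kappa-1}}+1)$ if $\kappa\ge1$. If $\kappa=0$, let $\mathcal R=\Fb$ and $T=1$. For odd $i$ and $l$ put
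\[
\alpha_z(i,l)=\sum_{j \bmod 2^\kappa}\varepsilon_z(i,j)\,T^{jl}\in\mathcal R .
\]
Whether this vanishes is independent of~$l$. For $\kappa\geq1$ it vanishes exactly when $\varepsilon_z(i,\cdot)$ has period $2^{\kappa-1}$, and for $\kappa=0$ exactly when $\varepsilon_z=0$. So we must prove that all the $\alpha_z(i,l)$ vanish.

Suppose not. Among the $z$ for which some $\alpha_z(i,l)$ is non-zero, choose one with $y_z$ of maximal order $n_0$. Put $n=M_0/n_0$, and choose $\eta\in\Fb$ of order $M_0$ with $\eta^n=y_z^{-1}$. Map $\Z[\zeta_M]$ to $\mathcal R$ by $\zeta_M\mapsto\eta T$. The inner sum in \eqref{coef} becomes
\[
\sum_{z'\,:\ y_{z'}=\eta^{-l}}x_{z'}^{\lambda i}\,\alpha_{z'}(\lambda i,l).
\]
For $l<n$ this is zero, since $\eta^l$ has order greater than~$n_0$. The remaining term $l=n$ gives
\[
x_z^\lambda\,\alpha_z(\lambda,n)+x_{z'}^\lambda\,\alpha_{z'}(\lambda,n)=0,
\]
where $z'$ is the other element of $Z$ with $y_{z'}=y_z$. If there is no such element, the second term is omitted.

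Fix the class of $\lambda$ modulo $2^\kappa$ so that $\alpha_z(\lambda,n)\ne0$, and take in turn $\lambda\equiv1$ and $\lambda\equiv-1 \bmod M_0$. We find that $z'$ exists and that $x_z^2=x_{z'}^2$. Hence $z'=z$, a contradiction.

\smallskip
For a function $F$ on $\Z^2$, define $F^{[2]}(2w)=F(w)$, and let $F^{[2]}$ vanish outside $2\Z^2$.

\smallskip
\emph{Step 3: $E=F+F^{[2]}$ for some periodic $F\colon\Z^2\to\F_2$ with spectrum in~$Z$.}
We use induction on $\kappa$, the case $\kappa=0$ being contained in Step~2. For $\kappa\geq 1$ there is a function $E_1$, with period $M/2$ and spectrum in $Z$, which agrees with $E$ outside $2\Z^2$. Indeed, if $\kappa=1$, then \eqref{half} says that each $\varepsilon_z$ is constant outside $2\Z^2$, and we extend it by that constant. If $\kappa\ge2$, two of the three vectors $w$ are allowed in \eqref{half} for each $w'\notin2\Z^2$, and we take $E_1=0$ on $2\Z^2$.

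Write $E=E_1+E_2^{[2]}$. The function $E_2$ has period $M/2$. Its spectrum lies in $Z$, because $Z$ is stable under squaring. Pairing $j$ with $j+M/2$ in the factors belonging to $E_1$, we find that, modulo squares,
\[
\Pi_M(E^\gamma)(X)=\Pi_{M/2}\bigl((E_1+E_2)^\gamma\bigr)(X^2),
\]
where the right side is formed with $\theta^2$ and~$\theta'^2$. So $E_1+E_2$ is null of level $M/2$. By induction it has the form $F_1+F_1^{[2]}$, and we take $F=F_1+E_2$.

\smallskip
Finally, apply Step~3 to $E=r^+$ and take the component of index~$z$. Since $z^{-1}\notin Z_0$, we have $r^+_z=r_z$. Since $F$ takes values in $\F_2$, the $z$-component of $F^{[2]}$ is $(F_{z^2})^{[2]}=(F_z^2)^{[2]}$. Hence $R_z=Q+Q^2$, where $Q=\sum_{i,j\ge1}F_z(i,j)U^iV^j$. This series is rational because $F_z$ is periodic.
\end{proof}

\section{Two exponents}

We use two classical results \cite[Theorems 7.13 and 18.1]{IK}. The first is the large sieve inequality
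\[
\sum_{\chi}\Bigl|\sum_{n\le Y}a_n\chi(n)\Bigr|^2\le(D^2+Y)\sum|a_n|^2,
\]
where $\chi$ runs over the primitive Dirichlet characters of conductor at most~$D$. The second is Linnik's theorem: the least prime in a reduced residue class is bounded by an absolute power of the modulus.

\begin{lemma}
Let $C\ge1$ be an integer, $k=20C^2$ and $\delta>0$. Let $q$ be sufficiently large in terms of $C$ and~$\delta$. Let $\mathcal L_1,\dots,\mathcal L_k$ be disjoint sets of primes less than $q$, each with at least $\delta q/\log q$ elements. Write $\mathcal P$ for the set of products $\ell_1\cdots\ell_k$ with $\ell_i\in\mathcal L_i$. There is a set $\mathcal B$ of at most $\sqrt q$ primes with the following property.

Let $L$ and $h$ be coprime positive integers with $Lh\le q^C$ and with no prime factor in $\bigcup\mathcal L_i$. Suppose that $h$ has no prime factor in~$\mathcal B$. Let $n_0$ be a class modulo $L$ which contains the largest number of elements of~$\mathcal P$. Then every reduced class modulo $h$ contains some $n\in\mathcal P$ with $n\equiv n_0 \bmod L$.
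\end{lemma}

\begin{proof}
Call a primitive character of conductor at most $q^C$ exceptional if its mean value on some $\mathcal L_i$ exceeds $q^{-1/(10C)}$ in absolute value. Apply the large sieve to $(\sum_{\ell\in\mathcal L_i}\chi(\ell))^{2C}$. Here $D^2=Y=q^{2C}$ and $\sum|a_n|^2\le(2C)!\,|\mathcal L_i|^{2C}$. It follows that there are $O(q^{2/5}\log^{2C}q)$ exceptional characters. Let $\mathcal B$ be the set of primes dividing their conductors. For large $q$ it has at most $\sqrt q$ elements.

Use characters modulo $Lh$ to compute the proportion of $\mathcal P$ lying in the required class. The characters which are trivial modulo $h$ contribute at least $1/(Lh)\ge q^{-C}$, by the choice of~$n_0$. Every other character has a conductor which shares a prime factor with $h$, so it is not exceptional. Together these contribute at most $q^{-k/(10C)}=q^{-2C}$ in absolute value. The proportion is therefore positive.
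\end{proof}

\begin{proposition}\label{two}
Suppose that \eqref{van} holds for infinitely many primes~$p$. If $z\in Z_0$ and $z^{-1}\notin Z_0$, then $R_z=Q^2+Q$ for some $Q\in\Fb(U,V)$.
\end{proposition}

\begin{proof}
Let $B$ be large in terms of~$N$. Choose distinct primes $p,p'>B$ which satisfy \eqref{van} and are congruent modulo $N^2B!$. Put $c_0=-p \bmod N$. Let $q$ be the least prime which does not divide $pp'(p-p')$. Then $q>B$, and every prime less than $q$, other than $p$ and $p'$, divides $p-p'$. Put $L=24N^3q^2$.

\smallskip
\emph{Two sets of divisors of $p-p'$.}
Let $C$ be an absolute constant, to be specified below, and put $k=20C^2$. We apply the lemma twice, always avoiding the primes $p$ and~$p'$. The sets of primes that we need exist by the prime number theorem for progressions modulo~$N$.

First apply it with $k+1$ in place of $C$, to sets of primes between $q/2$ and~$q$. This gives a set $\mathcal N$ of products, a set $\mathcal B'$ of excluded primes, and a most frequent class $n_0$ modulo~$q$.

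Then apply it with $C$, to sets $\mathcal L_1,\dots,\mathcal L_k$ of primes between $q/4$ and $q/2$ which lie outside~$\mathcal B'$. We take the primes of $\mathcal L_1$ congruent to $c_0/q$ modulo $N$, and the others congruent to~$1$. This gives a set $\mathcal M$ of products, a set $\mathcal B$ of excluded primes, and a most frequent class $m_0$ modulo $L$, with $0<m_0<L$. Note that $qm_0\equiv c_0 \bmod N$.

Every element of $\mathcal M$ or $\mathcal N$ divides $p-p'$. Define $a$ and $a'$ by
\[
am_0p\equiv a'm_0p'\equiv-n_0 \bmod q .
\]
Their residues are non-zero, and they are distinct because $q\nmid p-p'$. Form the function $\varphi$ of \S4. By Proposition~\ref{noncong}, it suffices to prove that $\varphi$ is invariant under~$\Gamma(L)$.

\smallskip
\emph{Cusps at which $\varphi$ is positive.}
Let $m>0$, $m\equiv m_0 \bmod L$, and let $b$ be prime to~$m$. Put
\[
v=qm,\qquad\beta=bq+am,\qquad\beta'=bq+a'm.
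\]
Both $\beta$ and $\beta'$ are prime to~$v$. Apply the lemma of \S3 at $\beta/v$ and $\beta'/v$. The growth estimate shows that the modular unit $\varphi^2$ has order zero at the cusp $b/m$. So $\varphi$ has a finite non-zero value there. The same lemma shows that this value is real, with sign
\begin{equation}\label{sign}
(-1)^{S_v(-N\beta,1)+S_v(-N\beta',1)} .
\end{equation}

Suppose now that $m\in\mathcal M$. By the lemma of this section, there is an $n\in\mathcal N$ with $n\equiv n_0 \bmod q$ and $n\equiv-bqp \bmod m$. As $p\equiv p' \bmod m$, we have
\[
\beta p\equiv\beta'p'\equiv-n \bmod v .
\]
The two sums in \eqref{sign} are therefore $S_v(Nn,p)$ and $S_v(Nn,p')$. Since $p\equiv p' \bmod N^2n$, Proposition~\ref{three} and \eqref{van} show that they are equal. We conclude that
\begin{equation}\label{pos}
\varphi(b/m)>0\qquad\text{if }m\in\mathcal M,\ \ m\equiv m_0 \bmod L,\ \ \gcd(b,m)=1 .
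\end{equation}

\smallskip
\emph{A cusp at which $\varphi$ is negative.}
Suppose that $\varphi$ is not invariant under $\Gamma(L)$. Every element of $\SL_2(\Z/L\Z)$ has a lift with entries $O(L^3)$: lift the bottom row to a primitive vector of size $O(L^2)$, complete it to a matrix, and adjust the top row. By Schreier's lemma, $\Gamma(L)$ is generated by matrices with entries $O(L^6)$. One such generator $\gamma$ changes the sign of~$\varphi$.

Hence $\varphi$ is negative at one of the cusps $1/m_0$ and $\gamma(1/m_0)$. Represent that cusp by a primitive vector $(b_1,m_1)\equiv(1,m_0) \bmod L$ of size $O(L^7)$. The matrices
\[
\begin{pmatrix}1&L\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\L&1\end{pmatrix}
\]
are squares in $\Gamma(L/2)$, so they fix~$\varphi$. Thus $\varphi(b/m)<0$ whenever
\[
b\equiv b_1 \bmod Lm_1\qquad\text{and}\qquad m\equiv m_1 \bmod Lb .
\]

The reduced class of $b_1$ modulo $Lm_1$ splits into $q$ reduced classes modulo $qLm_1$. We have $L\le q^3$ when $B$ is large. By Linnik's theorem, each of these classes contains a prime $b$ with $Lb\le q^C$, where $C$ is an absolute constant. This is our choice of~$C$.

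At least one of these $q$ primes lies outside~$\mathcal B$. It exceeds $q$, because $b\equiv1 \bmod L$, and it is prime to~$m_1$. The lemma now supplies $m\in\mathcal M$ with $m\equiv m_0 \bmod L$ and $m\equiv m_1 \bmod b$. For this $m$ we have $\varphi(b/m)<0$, which contradicts~\eqref{pos}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}

Return to an odd solution with $p>2^d$, and to the function $R$ attached to it in~\S2. Put $t=x^p$. The roots of the characteristic polynomial of $t$ modulo $2$ are the elements $x_z^p$ with $z\in Z_0$, and distinct $z$ give distinct roots.

\begin{proposition}\label{even}
If $R_z=Q^2+Q$ with $Q\in\Fb(U,V)$, then the root $x_z^p$ has even multiplicity.
\end{proposition}

\begin{proof}
Let $k\subset\Fb$ be any finite field containing $\mu_p$, the residue fields of $\mathcal O$ and the coefficients of~$Q$. The ring $\mathcal O\otimes W(k)$ is a product of discrete valuation rings, indexed by the homomorphisms $\iota$ of~\S2. Let $\mathcal O_z$ be the product of those with $\iota(x,y)=z$. Its rank $m$ over $W(k)$ is the multiplicity in question. Let $f\in W(k)[T]$ be the characteristic polynomial of $t$ on $\mathcal O_z$. Then $f\equiv(T-u_0^2)^m \bmod 2$, where $u_0^2=x_z^p$ and $u_0\ne0,1$.

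Write $(\ ,\ )_z$ for the product of the Hilbert symbols of the factors of~$\mathcal O_z$. For all $(\zeta,\xi)\in k^2$ outside a fixed curve,
\[
(1-[\zeta]x,\,1-[\xi]y)_z=(-1)^{\Tr_kR_z(\zeta,\xi)}=1 .
\]
Multiplying over the translates of $(\zeta,\xi)$ by $\mu_p\times\mu_p$, we obtain
\begin{equation}\label{tlevel}
\bigl(1-[\zeta^p]t,\ 1-[\xi^p](1-t)\bigr)_z=1,
\end{equation}
again outside a fixed curve.

Symbols of this kind can be computed by norms. For $u,v\in k$ put $\alpha=[u^2]$ and $\beta=[v^2]$. By \eqref{st} and the projection formula,
\begin{equation}\label{norm}
(\alpha-t,\ \beta-1+t)_z=\bigl(f(\alpha)f(1-\beta),\ \alpha+\beta-1\bigr),
\end{equation}
where the symbol on the right is that of $W(k)[1/2]$. Its entries are units for general $(u,v)$.

For a unit $\lambda$ of $W(k)$, define $\delta(\lambda)\in k$ by $\lambda\equiv[\bar\lambda](1+2\delta(\lambda)) \bmod 4$. Then $\delta$ is a homomorphism. Formula \eqref{step}, with $\pi=2$, gives the standard identity
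\[
(\lambda,\mu)=(-1)^{\Tr_k\delta(\lambda)\delta(\mu)}.
\]
From the congruence $[u^2]+[v^2]\equiv[u^2+v^2]+2[uv] \bmod 4$ we find
\[
\delta(\alpha-[u_0^2])=\frac{u_0}{u+u_0},\qquad
\delta(\alpha+\beta-1)=\frac{(u+1)(v+1)}{(u+v+1)^2}=:C(u,v).
\]
Write $f=(T-[u_0^2])^m+2f_1$. Then
\[
\delta(f(\alpha))=\frac{mu_0}{u+u_0}+\frac{\bar f_1(u^2)}{(u+u_0)^{2m}}
=\frac{mu_0}{u+u_0}+g(u)^2
\]
for some $g\in k(u)$. Likewise $\delta(f(1-\beta))$ is a rational function $g_1(v)$. So \eqref{norm} equals $(-1)^{\Tr_k\Phi(u,v)}$, where
\[
\Phi=\Bigl(\frac{mu_0}{u+u_0}+g(u)^2+g_1(v)\Bigr)\,C(u,v).
\]
This function does not change when $k$ is enlarged.

By \eqref{tlevel}, $\Phi(u^p,v^p)$ has trace zero at every point outside a fixed curve, over every finite extension of~$k$. By the Lang--Weil estimate, the Artin--Schreier cover that it defines is geometrically reducible. The extension $\Fb(u,v)/\Fb(u^p,v^p)$ has odd degree, so the cover defined by $\Phi$ is reducible too. That is, $\Phi=G^2+G$ with $G\in\Fb(u,v)$.

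Consequently, if $\Phi$ has a pole along $u=u_0$, its order is even and its leading coefficient is a square in $\Fb(v)$. Now $C(u_0,v)$ has a simple zero at $v=1$, so it is not a square. It follows that $g$ is regular at~$u_0$. If $m$ were odd, $\Phi$ would then have a simple pole along $u=u_0$, which is impossible.
\end{proof}

We can now prove Theorem~\ref{general}, and with it Theorem~\ref{main}. Suppose that its conclusion fails, for a given $d$, for infinitely many primes~$p$. For each of them there is an odd solution whose characteristic polynomial has, modulo $2$, a root of odd multiplicity outside~$\F_4$. Indeed, $0$ and $1$ are not roots, and the two roots of $T^2+T+1$ have equal multiplicities.

By the last paragraph of \S2, infinitely many of these solutions give the same admissible function $R=\sum R_z$. This function satisfies \eqref{van} for all the corresponding exponents. Take one of these solutions, and let $t_0=x_z^p\notin\F_4$ be a root of odd multiplicity. If $z^{-1}$ were in $Z_0$, we would have $t_0^{-1}+(1-t_0)^{-1}=1$, that is, $t_0^2+t_0+1=0$. Hence $z^{-1}\notin Z_0$. Propositions~\ref{two} and~\ref{even} now show that $t_0$ has even multiplicity. This contradiction completes the proof.

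\begin{proof}[Proof of the Corollary]
Let $p>\max(P(3),P(6))$, and suppose that $\Tr_{E/\Q}(\alpha^p)=0$. Since $2$ is inert in $E$, the three conjugates of $\alpha$ form an odd solution of $(\star)$ in the Galois closure $K$ of~$E$. By Theorem~\ref{main}, $K$ has degree~$6$. Its residue fields at $2$ have $8$ elements, and the conjugates of $t$ are its images under the group of order $6$ generated by $t\mapsto1/t$ and $t\mapsto1-t$. This group acts freely on $\F_8\smallsetminus\F_2$. So the characteristic polynomial of $t$ has six distinct roots modulo~$2$, contrary to Theorem~\ref{general}.
\end{proof}

\section{The conjecture of Freitas, Kraus and Siksek}

For a field of odd degree, Theorem~\ref{main} reduces Conjecture~1 to solutions whose Frey curve has potentially multiplicative reduction at some prime above~$2$. This is the situation that one has for free over~$\Q$. When $K$ is totally real, it allows us to dispense with condition (ii) of Theorem~\ref{old}, provided that (i) is imposed at each prime.

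\begin{proposition}
Let $K$ be totally real of odd degree. Suppose that every solution of $\lambda+\mu=1$ in $S$-units satisfies condition \textup{(i)} of Theorem~\ref{old} at every $\mathfrak q\in S$. Then Conjecture~1 is true for~$K$.
\end{proposition}

\begin{proof}
Suppose that $(\star)$ has solutions for arbitrarily large~$p$. By Theorem~\ref{main}, there is a $\mathfrak q\in S$ at which infinitely many of them have unequal valuations. In this situation the modular method of \cite{FS} produces an elliptic curve over $K$ with rational $2$-torsion, whose $j$-invariant is integral outside $S$ and is not integral at~$\mathfrak q$. For this formulation see \cite[Proposition~2.3 and Corollary~2.4]{FK}.

Let $\lambda$ be a Legendre parameter of this curve, and put $\mu=1-\lambda$. Then $j=2^8(1-\lambda\mu)^3/(\lambda\mu)^2$. Hence $\lambda$ and $\mu$ are $S$-units, and
\[
0>\ord_{\mathfrak q}j\ \ge\ 8\ord_{\mathfrak q}2-2\max(|\ord_{\mathfrak q}\lambda|,|\ord_{\mathfrak q}\mu|).
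\]
This contradicts~(i).
\end{proof}

\end{document}
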